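# The $C^\infty$ reflection principle for abstract CR manifolds of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a bi-Lipschitz CR homeomorphism between smooth abstract CR manifolds of any CR codimension is $C^\infty$ wherever the target has finite type in the senses of Bloom–Graham and of D'Angelo. The method also gives the $C^\infty$ version of the Baouendi–Jacobowitz–Treves theorem for essentially finite manifolds of finite type. For sources of finite type, it removes the wave front set and Levi form hypotheses from two theorems of Berhanu and Xiao.

## 1. Introduction

This paper concerns the question of when a CR mapping of finite regularity between $C^\infty$ CR manifolds must be $C^\infty$. Our main result, Theorem 2.2, gives an answer for CR equivalences under finiteness conditions on the Taylor series of the structure at one point. Neither manifold has to be embeddable, pseudoconvex or finitely nondegenerate, and the CR codimension is arbitrary.

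The model is the theorem of Baouendi, Jacobowitz and Treves [BJT]. Together with Tumanov's extension theorem [T1], it shows that a smooth CR diffeomorphism between real analytic, essentially finite CR manifolds of finite type is real analytic.

In the smooth category the subject begins with Fefferman [Fe] and Nirenberg, Webster and Yang [NWY]. Later local results rest on pseudoconvexity or on a pointwise nondegeneracy condition. Pseudoconvex hypersurfaces are treated by Bell and Catlin [BC] and Pinchuk and Tsyganov [PT], and Levi nondegenerate manifolds of higher codimension by Forstnerič [Fr] and Tumanov [T2]. Finitely nondegenerate manifolds and maps are treated by Ebenfelt [E], Kim and Zaitsev [KZ] and Lamel [La]. Berhanu and Xiao [BX] extended Lamel's theorem to abstract sources and proved Huang's conjecture on smoothness on a dense open set. Lamel and Mir [LM1], [LM2] obtained smoothness on a dense open set for much more general targets.

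Two obstacles separate these results from a smooth counterpart of [BJT]. First, the reflection identities cannot be solved by the implicit function theorem at a degenerate point. Second, an abstract CR manifold has no wedge to which CR functions extend. For this reason [BX] and [LM2] assume that wave front sets lie in an acute cone, or impose a condition that implies this. Example 2.8 shows that finite type does not imply it.

We overcome the second obstacle with Theorem 2.6, a substitute for the edge-of-the-wedge theorem that holds on every abstract CR manifold of finite type. It is derived from the theory of maximally hypoelliptic operators [RS], [HN1], [HN2], [St]. For the first obstacle we linearize the mapping equation at high frequency, in the spirit of Bony [Bo]. If the map is not smooth, its high frequency part yields a nearly holomorphic vector field that is nearly complex tangent to the target. The integral curves of this field contradict the finiteness hypothesis. We do not treat homeomorphisms that are merely continuous.

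Section 2 contains the statements, the proof of Theorem 2.6 and two examples. Theorems 2.4 and 2.5 are proved in Section 3 and Theorem 2.2 in Section 4. An algebraic lemma is proved in the appendix.

## 2. Main results and a preliminary theorem

Let $(M,\mathcal V)$ be a smooth abstract CR manifold of CR dimension $n\ge1$ and CR codimension $d\ge1$, and put $N=n+d$. Let $L_1,\dots,L_n$ be a local basis of $\mathcal V$, so that CR functions satisfy $L_ju=0$.

The formal Frobenius theorem and Borel's lemma provide, for each $x\in M$, a smooth local embedding $Z_x=(z,w):(M,x)\to(\mathbb C^n\times\mathbb C^d,0)$ such that every $L_jZ_x$ vanishes to infinite order at $x$. Locally we may take $Z_x$ smooth in $x$, with image
$$M_x=\{\rho_x=0\},\qquad \rho_x=\operatorname{Im}w-\psi_x(z,\operatorname{Re}w),\qquad \psi_x(0)=0,\quad d\psi_x(0)=0 .$$
We use $z$ and $s=\operatorname{Re}w$ as coordinates on $M$. The CR vector fields $\widetilde L_j=\partial_{\bar z_j}+\sum_l b_{jl}\partial_{s_l}$ of $M_x$ agree to infinite order at $x$ with a basis of $\mathcal V$. The formal manifold $M_x$ is unique up to formal biholomorphisms.

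**Definition 2.1** (see [BER], [DA]).

(a) $M$ is of *finite type* at $x$ if, for some $r$, the commutators of length at most $r$ of the $L_j,\bar L_j$ span $\mathbb CT_xM$.

(b) $M$ is of *finite D'Angelo type* at $x$ if $\operatorname{ord}(\rho_x\circ\gamma)/\operatorname{ord}\gamma$ is bounded over all nonconstant holomorphic germs $\gamma:(\mathbb C,0)\to(\mathbb C^N,0)$.

(c) Write the formal equation of $M_x$ as $\bar w=\sum_\alpha Q_\alpha(Z)\bar z^\alpha$. Then $M$ is *essentially finite* at $x$ if, for some $k_0$, the components of $Q_\alpha-Q_\alpha(0)$, $|\alpha|\le k_0$, generate an ideal of finite codimension in $\mathbb C[[Z]]$.

A locally bi-Lipschitz homeomorphism $F:M\to M'$ is called CR if $dF(\mathcal V)=\mathcal V'$ almost everywhere. Every $C^1$ CR diffeomorphism is such a map.

**Theorem 2.2.** *Let $M,M'$ be smooth abstract CR manifolds and $F:M\to M'$ a locally bi-Lipschitz CR homeomorphism. Suppose that $M'$ is of finite type at $p_0'=F(p_0)$.*

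*(i) If $M'$ is of finite D'Angelo type at $p_0'$, then $F$ is $C^\infty$ near $p_0$.*

*(ii) If $M'$ is essentially finite at $p_0'$, there is an integer $\ell$, depending only on $(M',p_0')$, such that $F$ is $C^\infty$ near $p_0$ whenever it is $C^\ell$.*

When $d=1$, a point of infinite type lies on a formal complex hypersurface contained in the manifold. Each of (b) and (c) then implies (a), which gives the following.

**Corollary 2.3.** *Every bi-Lipschitz CR homeomorphism between smooth abstract CR manifolds of hypersurface type and finite D'Angelo type is a $C^\infty$ diffeomorphism.*

We turn to targets of other dimensions. Let $M'\subset\mathbb C^{N'}$ be a smooth generic submanifold with defining functions $\rho_\mu$. Following [La], we call a $C^{k_0}$ CR map $H:M\to M'$, $k_0\ge1$, *$k_0$-nondegenerate* at $p_0$ if the vectors $L^\alpha\big(\rho_{\mu,Z'}(H,\bar H)\big)(p_0)$, $|\alpha|\le k_0$, span $\mathbb C^{N'}$.

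**Theorem 2.4.** *If the abstract CR manifold $M$ is of finite type at $p_0$, then every $C^{k_0}$ CR map $H:M\to M'$ that is $k_0$-nondegenerate at $p_0$ is $C^\infty$ near $p_0$.*

**Theorem 2.5.** *Let $M$ be an abstract CR manifold of finite type and CR dimension $n$. Let $M'\subset\mathbb C^{n+k}$, $k\ge1$, be a smooth strongly pseudoconvex hypersurface. Every $C^k$ CR map $H:M\to M'$ whose differential is injective on $\mathcal V$ is $C^\infty$ on a dense open subset of $M$.*

Theorem 2.4 is [BX, Theorem 2.3] with finite type in place of the hypothesis on the wave front set of the map. In [BX, Theorem 2.5] the source is assumed to be of finite type with $r=2$. All three theorems depend on the next result.

**Theorem 2.6.** *Let $M$ be of finite type at $p_0$, with $r$ as in Definition 2.1. There is a neighborhood $U$ of $p_0$ with the following property. Let $1<p<\infty$, $j\ge1$ and $k=jr$. Let $u_1,u_2\in L^p$ have compact support in $U$, and suppose that all $L_i^ku_1$ and $\bar L_i^ku_2$ are in $L^p$. Then $u_1=v+e$ on $U$, where*
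$$\|e\|_{L^p}\le C\|u_1-u_2\|_{L^p},\qquad \|v\|_{W^{j,p}}\le C\Big(\|u_1\|_{L^p}+\sum_i\big(\|L_i^ku_1\|_{L^p}+\|\bar L_i^ku_2\|_{L^p}\big)\Big).$$
*In particular, $u$ is smooth near $p_0$ if $L_i^ku$ and $\bar L_i^ku$ are continuous for all $i$ and all $k\ge0$.*

*Proof.* Let $X_1,\dots,X_{2n}$ be the real and imaginary parts of the $L_i$, and write $X_I$ for a word of length $|I|$ in them. Let $\mathfrak g$ be the free nilpotent Lie algebra of step $r$ on $2n$ generators.

We use the following known result. Let $P$ be a homogeneous noncommutative polynomial of degree $2k$. Suppose that, in each nontrivial irreducible unitary representation of $\exp\mathfrak g$, it acts injectively on the smooth vectors. Then $P(X)$ is maximally hypoelliptic wherever the $X_i$ satisfy Hörmander's condition of step $r$ ([RS], [HN1], [HN2]). Consequently there is an operator $T$ such that $TP(X)-I$ is smoothing, and $X_JTX_I$ is locally bounded on $L^p$ for $|I|+|J|\le2k$ and $1<p<\infty$ ([St, Chapter 8]).

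We check the hypothesis for
$$P=\sum_i\big(\bar L_i^kL_i^k+L_i^k\bar L_i^k\big),$$
by an argument of Kac [K, Chapter 3]. If a smooth vector $\xi$ satisfies $P\xi=0$, pairing with $\xi$ gives $L_i^k\xi=\bar L_i^k\xi=0$. Since $\mathfrak g$ is nilpotent, $L_i$ and $\bar L_i$ act locally nilpotently on the module $E=U(\mathfrak g_{\mathbb C})\xi$.

If $A,B\in\mathfrak g_{\mathbb C}$ act locally nilpotently on $E$, so does $e^{t\operatorname{ad}A}B$, which acts as $e^{tA}Be^{-tA}$. The span of the locally nilpotent elements is therefore a subalgebra, and so it is all of $\mathfrak g_{\mathbb C}$. Applying the Poincaré–Birkhoff–Witt theorem to a basis of such elements shows that $E$ has finite dimension.

A nilpotent Lie algebra of skew-Hermitian matrices is abelian. Thus $L_i$ is both normal and nilpotent on $E$, and hence zero. It follows that $\xi$ is invariant, so $\xi=0$.

Now write
$$Pu_1=\sum_i\big(\bar L_i^k(L_i^ku_1)+L_i^k(\bar L_i^ku_2)\big)+\sum_iL_i^k\bar L_i^k(u_1-u_2).$$
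Set $e=\sum_iTL_i^k\bar L_i^k(u_1-u_2)$ and $v=u_1-e$. The properties of $T$ give the bound for $e$, and they bound $X_Jv$ in $L^p$ for $|J|\le k$. Each coordinate vector field is a smooth combination of words of length at most $r$, so the bound for $v$ follows. For the last assertion take $u_1=u_2=\chi u$ with a cutoff $\chi$. ∎

**Example 2.7.** Neither finiteness hypothesis in Theorem 2.2 can be omitted. The manifold $S^3\times\mathbb C$ is of finite type, and it has the CR automorphisms $(x,\zeta)\mapsto(x,\zeta+u(x))$ for every $C^k$ CR function $u$. The manifold $S^3\times\mathbb R$ satisfies (b) and (c) of Definition 2.1, and every $C^k$ diffeomorphism of its second factor is a CR automorphism.

**Example 2.8.** Let $L_0=\partial_{\bar z}+b\,\partial_s$ be the CR vector field of $\{\operatorname{Im}w=(\operatorname{Re}z)^3\}\subset\mathbb C^2$. The Levi form has alternating signs at the points $x_j=(z,s)=((-2)^{-j},0)$. Choose polynomials $\phi_j(z,w)$ with $\phi_j(x_j)=0$, $d\phi_j(x_j)\ne0$, and $\operatorname{Im}\phi_j>0$ on a punctured neighborhood of $x_j$ in the hypersurface. Put
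$$u=z+\sum_j\epsilon_j\chi_j\phi_j^{3/2},\qquad L=L_0-\frac{L_0u}{\bar L_0u}\,\bar L_0,$$
where the cutoffs $\chi_j$ have small disjoint supports and equal $1$ near $x_j$.

If $\epsilon_j\to0$ fast enough, $L-L_0$ is smooth and flat at $0$. Hence $L$ defines a CR structure of finite type near $0$, and $Lu=0$. The wave front set of $u$ contains the covectors $d\phi_j(x_j)$, so it contains both characteristic directions at $0$.

## 3. Proofs of Theorems 2.4 and 2.5

Let $\mathcal A_j$ be the set of continuous functions $u$ such that $\bar L_{i_1}\cdots\bar L_{i_l}u$ is continuous for all $l\le j$, and let $\mathcal A=\bigcap_j\mathcal A_j$. By Friedrichs' lemma the product and quotient rules hold in $\mathcal A_1$. So each $\mathcal A_j$ is an algebra containing the reciprocals of its nonvanishing elements.

If $u$ is a $C^k$ CR function and $|\alpha|\le k$, then $\partial^\alpha\bar u\in\mathcal A$. Indeed, $\bar L_i\partial^\alpha\bar u=[\bar L_i,\partial^\alpha]\bar u$ is again a smooth combination of derivatives of $\bar u$ of order at most $k$.

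**Lemma 3.1.** *Let $M$ be of finite type at $p_0$ and let $H:M\to\mathbb C^{N'}$ be a $C^1$ CR map. Let $\Psi(x,Z')=\sum_lb_l(x)\Phi_l(Z')$ be a finite sum, with $b_l\in\mathcal A$ and $\Phi_l$ smooth and vector valued. Suppose that $\Psi(x,H(x))=0$ and that $\partial\Psi/\partial Z'$ has rank $N'$ at $(p_0,H(p_0))$. Then $H$ is smooth near $p_0$.*

*Proof.* Since $\bar L_i\bar H=0$, we have
$$\frac{\partial\Psi}{\partial Z'}(x,H)\,\bar L_iH=-\sum_l(\bar L_ib_l)\,\Phi_l(H).$$
If $H\in\mathcal A_j$, then every smooth function of $H$ is in $\mathcal A_j$. Cramer's rule then gives $\bar L_iH\in\mathcal A_j$ on a neighborhood of $p_0$ independent of $j$. By induction $H\in\mathcal A$. As $L_iH=0$, Theorem 2.6 applies. ∎

*Proof of Theorem 2.4.* Expand the equations $L^\alpha\big(\rho_\mu(H,\bar H)\big)=0$, $|\alpha|\le k_0$, by the chain rule. They have the form required in Lemma 3.1, with the $b_l$ polynomials in the $L^\beta\bar H$. The rows of $\partial\Psi/\partial Z'$ are the vectors $L^\alpha\big(\rho_{\mu,Z'}(H,\bar H)\big)$. ∎

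*Proof of Theorem 2.5.* We use the auxiliary CR functions of [BX, Section 4]. Let $E_l$ be the span of the $L^\alpha\big(\rho_{Z'}(H,\bar H)\big)$, $|\alpha|\le l$. Strong pseudoconvexity and the injectivity of $dH|_{\mathcal V}$ give $\dim E_1=n+1$. We work on the dense open set where $E_1,\dots,E_k$ have locally constant dimensions.

If $\dim E_k=n+k$, Theorem 2.4 applies. Otherwise $E_l=E_{l+1}$ for some $l<k$. Choose a $C^1$ basis $W_1,\dots,W_m$ of the annihilator of $E_l$ whose matrix contains an identity block. Since $E_{l+1}=E_l$, each $L_iW_j$ annihilates $E_l$. Its entries in that block vanish, so $L_iW_j=0$ and $\bar W_j\in\mathcal A$.

Apply Lemma 3.1 to the system
$$L^\alpha\big(\rho(H,\bar H)\big)=0\quad(|\alpha|\le l),\qquad \rho_{\bar Z'}(H,\bar H)\cdot\bar W_j=0\quad(1\le j\le m).$$
A vector in the kernel of its $Z'$-differential lies in the span of the $W_j$, so it is complex tangent to $M'$. It is also Levi orthogonal to that span, and hence is zero. ∎

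## 4. Proof of Theorem 2.2

Primes denote objects attached to $M'$, and $\partial\rho$ denotes the matrix $\rho_Z$. The hypotheses in (i) and (ii) enter only through the following lemma, which is proved in the appendix.

**Lemma 4.1.** *Under the hypothesis of (i) or (ii) on $M'$, there are an integer $\kappa$, a number $t_0>0$ and a neighborhood $U'$ of $p_0'$ with the following property. For $q\in U'$ and $0<t<t_0$, there is no holomorphic map $\gamma:\{|\zeta|\le t\}\to\mathbb C^N$ satisfying*
$$\gamma(0)\in M'_q,\quad|\gamma(0)|<t_0,\quad|\gamma'(0)|=1,\quad|\gamma'|\le2,\quad|\rho'_q\circ\gamma|\le t^\kappa$$
*and, in case (ii), also $|(\widetilde L'^{\alpha}\partial\rho'_q)(\gamma)\,\gamma'|\le t^\kappa$ for $|\alpha|\le k_0$.*

Here functions on $M'_q$ are extended independently of $\operatorname{Im}w$.

Let $r$ be the number in Definition 2.1(a) for $(M',p_0')$. We shall work along a sequence $\lambda\to\infty$, with
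$$\eta=\frac1{20r\kappa},\qquad\sigma=\lambda^{-\eta},\qquad\tau=\sigma^{2r}.$$
In case (ii) we fix $\ell>r$ with $\eta(\ell-k_0)\ge k_0+3$. In that case $F$ is a $C^\ell$ diffeomorphism, so $M$ is also of finite type, with the same $r$.

Constants are independent of $\lambda$. A quantity is *negligible* if it is $O(\lambda^{-J})$ for every $J$. *Locally* means on a ball of radius $c\sigma$ about the base point of a model $M_x$ or $M'_q$. The constant $c>0$ may decrease finitely many times.

Let $\mathcal K$ be the class of functions $K$ on $\mathbb R^d$ with $\widehat K\in C_0^\infty(\mathbb R^d\setminus0)$. Put
$$K*u(z,s)=\lambda^d\int K(\lambda(s-s'))\,u(z,s')\,ds'.$$
For $u$ bounded by a power of $\lambda$, truncating this integral to the ball under consideration causes a negligible error on smaller balls.

### 4.1 Holomorphic smoothing

We use a variant of the Baouendi–Treves operator [BT]. Let $\widehat K\in C_0^\infty(\mathbb R^d)$ and $\lambda\le\mu\le\lambda^2$. Let $u$ be defined locally on a model $\{\rho=0\}$. Assume that its sup norm and Lipschitz constant are bounded by a power of $\lambda$, and that the $L_ju$ are negligible. The $\widetilde L_ju$ are then negligible too.

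On the tube $\{|Z|<c\sigma,\ |\rho|<2/\mu\}$ set
$$Iu(z,w)=\mu^d\int K(\mu(w-w'))\,\chi\big(\mu\sigma(\operatorname{Re}w-s')\big)\,u(z,s')\,dw',\qquad w'=s'+i\psi(z,s'),$$
where $\chi\in C_0^\infty$ equals $1$ near $0$.

Since $\psi_s=O(\sigma)$, the argument of the entire function $K$ has bounded imaginary part. So the kernel decays rapidly in $\mu|\operatorname{Re}w-s'|$, and it is negligible where $d\chi\ne0$. Differentiating in $\bar z_j$ applies $\widetilde L_j$ to the integrand. Hence $\bar\partial Iu$ is negligible.

Let $S_{K,\mu}u$ be the convolution of $Iu$ in $\mathbb C^N$ with a radial mollifier of radius $c/\mu$. It differs negligibly from $Iu$, and on $\{|\rho|<1/\mu\}$,
$$|\nabla^jS_{K,\mu}u|\le C_j\mu^j\sup|Iu|,\qquad \nabla^j\bar\partial S_{K,\mu}u\ \text{ is negligible for every }j.\tag{4.1}$$

If $\int K=1$, Stokes' theorem shows that $I1-1$ is negligible. Up to negligible errors we then have
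$$|S_{K,\mu}u-u|\le \frac{C\operatorname{Lip}(u)}{\mu}\ \text{ on }\{\rho=0\},\qquad|a\,S_{K,\mu}u|\le C\sup|au|+\frac{C\sup|u|}{\mu}.\tag{4.2}$$
In the second estimate $u$ is vector valued and $a$ is a matrix function with bounded gradient.

Now let $\mu=\lambda$ and $K\in\mathcal K$. On the model, with $y=\lambda(s-s')$, Taylor's formula gives $\lambda(w-w')=y+i\psi_sy+O(|y|^2/\lambda)$. Expand the kernel and the Jacobian to high order in $\psi_s$ and $1/\lambda$. For each $J$ this gives a finite expansion
$$S_{K,\lambda}u=K*u+\sum_ic_i\,K_i*u+O(\lambda^{-J}).\tag{4.3}$$
The $K_i$ have the form $y^\alpha\partial^\beta K$, so they lie in $\mathcal K$. The scalar functions $c_i$ are bounded in $C^\infty$ and satisfy $|c_i|\le C\sigma$. At other points of the tube the same formula holds with $K$ replaced by a bounded imaginary translate. Iterating (4.3) gives an inverse expansion of the same kind:
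$$K*u=S_{K,\lambda}u+\sum_ic_i\,S_{K_i,\lambda}u+O(\lambda^{-J}).\tag{4.4}$$

### 4.2 Two lemmas

**Lemma 4.2.** *Let $u$ be smooth and locally defined on $M'$, or on $M$ in case (ii). Suppose that $|L_i^ku|\le C_k$ for all $i,k$, that $|\nabla u|\le\lambda^C$, and that $|\operatorname{Re}u|\le\delta$ with $\delta\ge\lambda^{-C}$. Then for every $j\ge1$ we have, locally,*
$$u=v+O(\sigma^{-1/2}\delta),\qquad\|v\|_{C^j}\le C\sigma^{-(j+1)r}.$$

*Proof.* Apply Theorem 2.6, with $j+1$ in place of $j$, to $u_1=\chi u$ and $u_2=-\chi\bar u$. Here $\chi$ is a real cutoff at scale $\sigma$. For large $p$, Sobolev's inequality gives the bound for $v$.

The remainder $e$ is $O(\delta)$ in $L^p$. Its $C^1$ norm is bounded by a power of $\lambda$ whose exponent does not depend on $p$. Interpolation gives $|e|\le C\sigma^{-1/2}\delta$ when $p$ is large enough. ∎

The next lemma produces holomorphic discs. Direct integration of a nearly holomorphic field could amplify its errors exponentially, so we use Bernstein's maximum principle method. We identify a $\mathbb C^N$-valued function $V$ with $\sum V^j\partial/\partial Z_j$.

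**Lemma 4.3.** *Let $\rho$ range over a bounded set of smooth $\mathbb R^d$-valued functions, with $\rho(Z_1)=0$. Put $\mathcal U_a=\{|Z-Z_1|<a\tau,\ |\rho|<a/\lambda\}$. Suppose that on $\mathcal U_a$, for every $j\ge0$,*
$$|\nabla^jV|\le C_j\lambda^j,\qquad\nabla^j\bar\partial V\text{ is negligible},\qquad|V\rho|\le\frac C{\lambda\tau}.$$
*Then there is a holomorphic polynomial curve $\gamma$ with $\gamma(0)=Z_1$ and $\gamma'(0)=V(Z_1)$ such that, for $|\zeta|\le\tau^4$,*
$$\gamma(\zeta)\in\mathcal U_a,\qquad\gamma'(\zeta)=V(\gamma(\zeta))+O(1/\lambda)=V(Z_1)+O(\tau).$$

*Proof.* Let $(H_t)$ be the assertion that $|V^jZ|\le C_{j,a'}t^{1-j}$ on $\mathcal U_{a'}$, for all $j\ge1$ and $a'<a$. Here $V^j$ is the $j$-th power of the vector field. The assertion holds for $t=1/\lambda$. We show that $(H_t)$ implies $(H_{t'})$ with $t'=\tau\sqrt t$, provided $1/\lambda\le t\le\tau^2$.

Consider the real integral curves of $e^{i\theta}V+e^{-i\theta}\bar V$. A curve starting in $\mathcal U_{a'}$ stays in a slightly larger such set for time $c\tau$. Its $j$-th derivative equals $e^{ij\theta}V^jZ$ up to a negligible error. So along it the $j$-th derivative of $V\rho$ is $O(t^{-j})$, while $V\rho=O(1/(\lambda\tau))$. The Landau–Kolmogorov inequality of high order bounds the first derivative by $C/(\lambda\tau^2t)$. Using two values of $\theta$, we get
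$$|\partial\bar\partial\rho(V,\bar V)|\le\frac C{\lambda\tau^2t}.$$
Therefore cutoffs of the form $\chi=\chi_1(\lambda\rho)\chi_2((Z-Z_1)/\tau)$ satisfy
$$|V\chi|^2+|\partial\bar\partial\chi(V,\bar V)|\le Ct'^{-2}.$$

Let $h=V^jZ$, and consider
$$\Phi=\chi^2|Vh|^2+At'^{-2}|h|^2.$$
The functions $h$ and $Vh$ are holomorphic up to negligible errors. By the Cauchy–Schwarz inequality, for a large constant $A$ we have $\partial\bar\partial\Phi(V,\bar V)\ge t'^{-2}|Vh|^2$ up to a negligible error.

At a maximum point of $\Phi$ on $\operatorname{supp}\chi$, either $\chi=0$ or $Vh$ is negligible. Thus $\chi|Vh|\le Ct'^{-1}\sup_{\operatorname{supp}\chi}|h|$ up to a negligible error. Induction on $j$, starting from $|VZ|\le C$, proves $(H_{t'})$.

After a number of steps independent of $\lambda$ we reach $(H_{\tau^3})$. Put
$$\gamma(\zeta)=\sum_{j\le J}(V^jZ)(Z_1)\,\zeta^j/j!.$$
Take $J$ large and $0\le t\le\tau^4$. By Taylor's formula, $\gamma(te^{i\theta})$ and its $t$-derivative agree up to $O(\lambda^{-3})$ with the corresponding real integral curve through $Z_1$ and its derivative. The conclusions follow. ∎

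### 4.3 Completion of the proof

**Step 1. Choice of a point and a frequency.** Fix coordinates on $M$ and $M'$, and a small ball $B$ about $p_0$ with $F(\bar B)\subset U'$. We take $B$ so small that Theorem 2.6 applies near $F(\bar B)$, and also near $\bar B$ in case (ii). Cut off $F$ outside a neighborhood of $\bar B$. Let $F=\sum F_\mu$, $\mu=1,2,4,\dots$, be its Littlewood–Paley decomposition, so that $|F_\mu|\le C/\mu$.

Fix an integer $m\ge1$, and let $\operatorname{dist}(x)$ be the distance from $x$ to the complement of $B$. For $\Lambda\ge1$ the number
$$A_\Lambda=\sup_{\mu,x}\ \mu\,\big(1+\min(\mu,\Lambda)\operatorname{dist}(x)^{1/\eta}\big)^m\,|F_\mu(x)|$$
is finite. If $A_\Lambda$ stays bounded as $\Lambda\to\infty$, then $F\in C^m(B)$. Since $B$ does not depend on $m$, it suffices to derive a contradiction from $A_\Lambda\to\infty$.

Choose $(\lambda,x_0)$ attaining at least half the supremum, and put $\epsilon=|F_\lambda(x_0)|$. Then
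$$\lambda\to\infty,\qquad \operatorname{dist}(x_0)/\sigma\to\infty,\qquad c\lambda^{-m-1}\le\epsilon\le C/\lambda.$$
In case (ii) we also have $\epsilon\le C\lambda^{-\ell}$. Comparing weights gives
$$|F_\mu(x)|\le C\epsilon\max\{\lambda/\mu,\ (\lambda/\mu)^{m+1}\}\qquad\text{for }|x-x_0|\le\sigma .$$

Let $G=\sum_{\mu\le\lambda}F_\mu$ and $k=2m+4$. Locally,
$$|F-G|\le C\epsilon,\qquad|\nabla G|\le C,\qquad|\nabla^jG|\le C\epsilon\lambda^j\quad(j=k-1,\,k).\tag{4.5}$$
For the last estimate, apply the local Bernstein inequality to the terms with $\mu\ge\lambda^{1/2}$. The other terms contribute at most $C\lambda^{j/2}\le C\epsilon\lambda^j$.

Since $(\epsilon\lambda^{k-1})^{1/(k-2)}\ge c\lambda^{1/2}\gg1/\sigma$, interpolation on the ball gives
$$|\nabla^jG|\le C(\epsilon\lambda^{k-1})^{(j-1)/(k-2)},\qquad 1\le j<k.$$
By the chain rule, for $\Phi$ in a bounded set of smooth maps,
$$\nabla^k(\Phi\circ G)=\Phi'(G)\nabla^kG+O(\epsilon\lambda^{k-1}).\tag{4.6}$$

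Put $q=F(x_0)$, $\rho=\rho'_q$, $f=Z'_q\circ F$ and $g=Z'_q\circ G$. From now on we use the coordinates $(z,s)$ of $M_{x_0}$. The estimates (4.5) and (4.6) hold for $f,g$ in these coordinates. Moreover $\rho(f)=\rho(g)=0$, and locally the $L_jf$ are negligible.

**Step 2. The high frequency part of $f$.** For $K\in\mathcal K$ set
$$v_K=\epsilon^{-1}K*f,\qquad h_K=\epsilon^{-1}S_{K,\lambda}f,\qquad\nu_K=\partial\rho(f)\,v_K .$$
Write $K=\sum_{|\alpha|=k}\partial^\alpha K_\alpha$ with Schwartz functions $K_\alpha$, real if $K$ is real. Then
$$K*f=K*(f-g)+\lambda^{-k}\sum K_\alpha*\partial_s^\alpha g.\tag{4.7}$$
Hence $|v_K|\le C$. By (4.1) and (4.3),
$$|\nabla^jh_K|\le C_j\lambda^j,\qquad h_K=v_K+O(\sigma).$$

The equations $\rho(f)=\rho(g)=0$, together with (4.6), give
$$\operatorname{Re}\big(\partial\rho(f)(f-g)\big)=O(\epsilon^2),\qquad\operatorname{Re}\big(\partial\rho(f)\partial_s^\alpha g\big)=O(\epsilon\lambda^{k-1})\quad(|\alpha|=k).$$
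Since $\partial\rho(f)$ is Lipschitz, (4.7) yields
$$\operatorname{Re}\nu_K=O(1/\lambda)\qquad\text{for real }K\in\mathcal K.\tag{4.8}$$

We claim that, along a subsequence, there are $K^\circ\in\mathcal K$ and points $x_1$ with
$$|x_1-x_0|\le C/\lambda,\qquad|h_{K^\circ}(x_1)|\ge c>0.\tag{4.9}$$
By (4.5), the distribution $\epsilon^{-1}\nabla_y^k[F(x_0+y/\lambda)]$ is, on expanding balls, the sum of a bounded function and the $k$-th derivatives of a bounded function. A subsequence therefore has a tempered limit.

This limit is not a polynomial. Indeed, $|F_\lambda(x_0)|=\epsilon$, and the Littlewood–Paley kernel is a sum of $k$-th derivatives of Schwartz functions all of whose moments vanish.

By (4.6), the corresponding limit $U$ for $f$ is obtained by a linear change of variables and an injective linear map. So $U$ is not a polynomial either. Differentiate and rescale the relation that $\widetilde L_jf$ is negligible, using $b_{jl}(0)=0$. In the limit this gives $\partial_{\bar z_j}U=0$.

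Thus $\widehat U$ is supported where the frequency dual to $z$ vanishes, and its support contains a point where the frequency dual to $s$ does not. The convolution of $U$ in $s$ with some $K^\circ\in\mathcal K$ is then nonzero. This convolution is the limit of $\nabla_y^k[v_{K^\circ}(y/\lambda)]$, which proves (4.9).

**Step 3. Tangency in case (i).** We show that, locally and for all $K\in\mathcal K$,
$$|\partial\rho(f)\,h_K|\le\frac{C_K}{\lambda\tau}.\tag{4.10}$$
Suppose that $|\nu_K|\le C_K\delta$ for all $K\in\mathcal K$. This is true with $\delta=1$. Put $\delta'=\sigma\delta+1/\lambda$. By (4.3),
$$\partial\rho(f)\,h_K=\nu_K+O(\delta').\tag{4.11}$$

Let $K$ be real. We pass to $M'$, where $\partial\rho$ is smooth. Because $F$ is bi-Lipschitz and CR, the function $h_K\circ F^{-1}$ has Lipschitz constant $O(\lambda)$ and negligible $L'$-derivatives. Smooth it as in Section 4.1, with $\mu=\lambda^2$ and a kernel of integral $1$. The result $\tilde h$ differs from it by $O(1/\lambda)$.

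The components of $\partial\rho\,\tilde h$ have bounded $L'$-derivatives of all orders. By (4.8) and (4.11), their real parts are $O(\delta')$. Lemma 4.2 with $j=1$ gives
$$\nu_K=v\circ F+O(\sigma^{-1/2}\delta'),\qquad\|v\|_{C^1}\le C/\tau .$$

Choose $K_0$ with $\int K_0=1$, $\widehat K_0\in C_0^\infty$ and $\widehat K_0\widehat K=0$. Then $K_0*v_K$ is negligible, so $K_0*\nu_K=O(1/\lambda)$. On the other hand,
$$K_0*(v\circ F)=v\circ F+O(1/(\lambda\tau)).$$
Combining these facts bounds $v\circ F$, and hence gives
$$|\nu_K|\le C_K\Big(\sigma^{1/2}\delta+\frac1{\lambda\tau}\Big).$$
By linearity this also holds for complex $K$. After a number of repetitions depending only on $\eta$, we may take $\delta=1/(\lambda\tau)$. Then (4.11) gives (4.10).

**Step 3′. Tangency in case (ii).** We show that, for all $K\in\mathcal K$,
$$|(\widetilde L'^\alpha\partial\rho)(f)\,h_K|\le C_K/\lambda,\qquad|\alpha|\le k_0.\tag{4.12}$$
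This contains (4.10). Let $P$ be the Taylor polynomial of $f$ of order $\ell$ at $x_0$. Put
$$a=\partial\rho(P),\qquad \Theta(x,R)=\rho(P+R)-\rho(P)-2\operatorname{Re}(aR).$$
The function $\Theta$ vanishes to second order at $R=0$, and both $f-P$ and $g-P$ are $O(\sigma^\ell)$. Hence
$$\Theta(x,f-P)=\Theta(x,g-P)+O(\sigma^\ell\epsilon).$$
With $R=g-P$, the chain rule and the Gagliardo–Nirenberg inequalities give
$$|\nabla^k[\Theta(x,R)]|\le C\|R\|_\infty\big(\|\nabla^kR\|_\infty+\sigma^{-k}\|R\|_\infty\big)\le C\sigma^\ell\epsilon\lambda^k .$$
We have $\rho(f)=0$, and convolution with $K\in\mathcal K$ makes a function that is bounded in $C^\infty$ negligible. Arguing as in (4.7), we find that $\operatorname{Re}K*(af)=O(\sigma^\ell\epsilon)$ for real $K$.

Expand $a$ by Taylor's formula under the convolution, and use (4.4). Up to $O(\lambda^{-J})$, with $J$ as large as we please, $\epsilon^{-1}K*(af)$ equals
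$$W=a\Big(h_K+\sum_ic_ih_{K_i}\Big)+\frac1\lambda\sum_ia_ih_{K_i'} .$$
The coefficients are bounded in $C^\infty$, and the expression in parentheses is $v_K+O(\lambda^{-J})$. So $W$ has bounded $L$-derivatives of all orders, and $\operatorname{Re}W=O(\sigma^\ell)$.

Lemma 4.2 gives
$$W=v+O(\sigma^{\ell-1/2}),\qquad \|v\|_{C^j}\le C\sigma^{-(j+1)r}\le C\lambda^{j/2}.$$
Convolve with a kernel in $\mathcal K$ whose Fourier transform equals $1$ on $\operatorname{supp}\widehat K$. This changes $W$ by $O(\lambda^{-J})$ and makes $v$ of size $O(\lambda^{-j/2})$. Taking $j$ and $J$ large, we get $W=O(\lambda^{-k_0-2})$. Interpolation with $|\nabla^iW|\le C_i\lambda^i$ yields $L^\alpha W=O(1/\lambda)$ for $|\alpha|\le k_0$.

We now prove $(L^\alpha a)h_K=O(1/\lambda)$ for all $K$, by induction on $|\alpha|$. The $L$-derivatives of the functions $h_K$ are negligible. So the Leibniz formula for $L^\alpha W$ and the induction hypothesis give $(L^\alpha a)v_K=O(1/\lambda)$, first for real $K$ and then for all $K$. Formula (4.3) gives the same estimate for $h_K$.

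Finally, $L^\alpha a=L^\alpha(\partial\rho(f))+O(\sigma^{\ell-k_0})$. Since $F$ is a $C^\ell$ CR diffeomorphism, each $(\widetilde L'^\alpha\partial\rho)(f)$ is, up to a negligible error, a bounded linear combination of the $L^\beta(\partial\rho(f))$ with $|\beta|\le|\alpha|$. This proves (4.12).

**Step 4. The contradiction.** Near $M'_q$ define
$$V=S_{K_0,A\lambda}\big(h_{K^\circ}\circ F^{-1}\big),$$
where $\widehat K_0\in C_0^\infty$, $\int K_0=1$ and $A$ is a large constant. Let $Z_1=f(x_1)$. By (4.2) and (4.9), $|V(Z_1)|\ge c/2$. By (4.1), (4.2) and (4.10), $V$ satisfies the hypotheses of Lemma 4.3 with $a=1/A$. In case (ii), (4.2) and (4.12) also give $(\widetilde L'^\alpha\partial\rho)V=O(1/\lambda)$ for $|\alpha|\le k_0$.

Take the disc provided by Lemma 4.3. Rescale its parameter so that $|\gamma'(0)|=1$, and restrict it to $|\zeta|\le t=\tau^5$. Then $|\gamma'|\le2$, and the quantities in Lemma 4.1 that must be at most $t^\kappa$ are $O(1/\lambda)$. Since $t^\kappa=\lambda^{-1/2}$, this contradicts Lemma 4.1 for large $\lambda$. Theorem 2.2 is proved. ∎

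## 5. Appendix: proof of Lemma 4.1

In case (i), let $\Delta$ be an integer bounding the ratios in Definition 2.1(b) at $p_0'$, and put $D=\Delta^N$. In case (ii), let $D$ be the codimension of the ideal in Definition 2.1(c). Take $\kappa=4D+1$.

If the lemma fails, there is a sequence of discs as in its statement with $q\to p_0'$, $t\to0$ and $\gamma(0)\to0$. Translate so that $\gamma(0)=0$. The translated defining functions $\rho$ converge in $C^\infty$ to $\rho'_{p_0'}$. Put $\Gamma(\zeta)=\gamma(t\zeta)$. By interpolation, a function that is $O(t^\kappa)$ and has bounded derivatives of all orders on $\{|\zeta|\le1/2\}$ has Taylor coefficients $O(t^{\kappa/2})$ at $0$.

**Claim.** *Along a subsequence there are holomorphic polynomial maps $\Phi\to\Phi_\infty$ of bounded degree with two properties. The components of $\Phi_\infty$ generate an ideal of codimension at most $D$ in $\mathbb C[[Z]]$, and the $D$-jet of $\Phi\circ\Gamma$ at $0$ is $O(t^{\kappa/4})$.*

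*Case (i).* We use D'Angelo's decomposition [DA]. Write the Taylor polynomial of degree $\kappa$ of the component $\rho_\mu$ as
$$2\operatorname{Re}h_\mu+\sum_{1\le|\alpha|\le\kappa}a_{\mu\alpha}(Z)\bar Z^\alpha=2\operatorname{Re}h_\mu+|f_\mu|^2-|g_\mu|^2.$$
Here $h_\mu$ and $a_{\mu\alpha}$ are holomorphic polynomials vanishing at $0$. The vectors $f_\mu$ and $g_\mu$ have components $(a_{\mu\alpha}+Z^\alpha)/2$ and $(a_{\mu\alpha}-Z^\alpha)/2$, respectively.

The pure Taylor coefficients of $\rho_\mu\circ\Gamma$ show that the $D$-jet of $h_\mu\circ\Gamma$ is $O(t^{\kappa/2})$. Let $A$ and $B$ be the matrices whose columns are the Taylor coefficients of orders $1,\dots,D$ of $f_\mu\circ\Gamma$ and $g_\mu\circ\Gamma$. The mixed coefficients show that $A^*A-B^*B=O(t^{\kappa/2})$.

The square root of positive semidefinite matrices is Hölder continuous with exponent $1/2$. Polar decomposition therefore gives a unitary matrix $U_\mu$ with $A-U_\mu B=O(t^{\kappa/4})$. Set
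$$\Phi=(h_\mu,\ f_\mu-U_\mu g_\mu)_\mu$$
and pass to a convergent subsequence.

We have $|\rho'_{p_0'}|\le C|\Phi_\infty|+C|Z|^{\kappa+1}$ and $\kappa>\Delta$. So the normalized order of vanishing of $\Phi_\infty$ along every holomorphic curve is at most $\Delta$. By [DA, Theorem 2.7], an ideal in $N$ variables with this property has codimension at most $\Delta^N$.

*Case (ii).* Let $\bar w=Q(Z,\bar z)=\sum Q_\alpha(Z)\bar z^\alpha$ be the formal equation of $\{\rho=0\}$. In the coordinates $(Z,\bar z)$ on this formal manifold, $\widetilde L'_j=\partial_{\bar z_j}$, and $\partial\rho$ is an invertible matrix times $Q_Z$. Hence, modulo $\rho$, the rows of $\partial_{\bar z}^\alpha Q_Z$ are combinations of the rows of $\widetilde L'^\beta\partial\rho$, $|\beta|\le|\alpha|$. The coefficients are formal series whose jets remain bounded along the sequence.

It follows that, for $|\alpha|\le k_0$, the Taylor coefficients in $(\zeta,\bar\zeta)$ of
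$$\partial_{\bar z}^\alpha Q_Z\big(\Gamma,\overline{z\circ\Gamma}\big)\,\Gamma'$$
are $O(t^{\kappa/2})$. Setting $\bar\zeta=0$ gives the same bound for $(Q_\alpha\circ\Gamma)'$. Let $\Phi$ consist of the Taylor polynomials of degree $\kappa$ of $Q_\alpha-Q_\alpha(0)$, $|\alpha|\le k_0$. By Nakayama's lemma, this truncation does not change the limiting ideal. The claim is proved.

Now work modulo terms of degree greater than $D$. The linear map $(u_i)\mapsto\sum u_i\Phi_{\infty,i}$ has image of codimension at most $D$. Fix a complement of its kernel. Far along the sequence, the map $(u_i)\mapsto\sum u_i\Phi_i$ is uniformly injective on this complement, and its image also has codimension at most $D$.

Choose a coordinate $Z_j$ with $|\gamma_j'(0)|\ge N^{-1/2}$. The image just described contains a polynomial
$$u=\sum_{l=0}^Dc_lZ_j^l,\qquad \max_l|c_l|=1,$$
and the corresponding $u_i$ are bounded. By the claim, the $D$-jet of $u\circ\Gamma$ is $O(t^{\kappa/4})$.

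On the other hand, $\Gamma_j=tb$, where $b$ is bounded, $b(0)=0$ and $|b'(0)|\ge N^{-1/2}$. So the $D$-jet of $u\circ\Gamma=\sum c_lt^lb^l$ has norm at least $ct^D$. Since $\kappa/4>D$, this is a contradiction. ∎
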